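\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Nilpotence for the odd-primary Steenrod algebra]{Nilpotence and Quillen stratification for the odd-primary Steenrod algebra, and the nilpotence order of $\beta_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

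\begin{abstract}
Palmieri described the cohomology of the mod $2$ Steenrod algebra up to $F$-isomorphism and conjectured an analogue at odd primes. We prove this conjecture, together with the corresponding nilpotence theorem. The starting point is a relation among the Kervaire classes $b_j$, which we prove by detection in a cyclic group. We also show that $\beta_1^{p^2-p}=0$ in the stable stems. This is the case left open by Toda and by Lee and Ravenel, and it determines the nilpotence order of $\beta_1$ at every odd prime.
\end{abstract}

\maketitle

\section*{Introduction}

Quillen \cite{Qui} showed that the cohomology of a finite group is determined, up to nilpotent elements and $p$-th powers, by its elementary abelian subgroups. Palmieri \cite{Pal99,Pal01} proved a version of this for the mod $2$ Steenrod algebra, which describes the whole Adams $E_2$ page of the sphere up to $F$-isomorphism. He also proved an analogue of the nilpotence theorem of Devinatz, Hopkins, and Smith \cite{DHS}. Both results depend on a theorem of Lin \cite{Lin}, which says that the classes $[\xi_t^{2^s}]$ are nilpotent when $s\geq t$.

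At an odd prime $p$, the analogue of Lin's theorem has been missing. Let $A$ be the dual Steenrod algebra. If $\xi_t^{p^s}$ is primitive in a quotient Hopf algebra $B$ of $A$, it defines a class $b_{t,s}\in H^2(B)$. For $B=A$ and $t=1$ these are the Kervaire classes $b_s$. At the prime 2, nilpotence can be deduced from commutator relations such as $h_0h_1=0$. At odd primes these relations give equations such as $b_1^{p+1}=\pm b_0^pb_2$, which do not force nilpotence. The class $b_1$ was known to be nilpotent at $p=3$ by a calculation of Nakamura (see \cite{Pal01}); as far as we know, even this case was open for $p\geq5$.

The following statement collects Palmieri's odd-primary conjectures in the form in which we will prove them. Let
$$D=A/(\xi_1^p,\xi_2^{p^2},\xi_3^{p^3},\dots).$$
This is a normal quotient Hopf algebra, so $A$ coacts on $H^*(D)$ by conjugation. We write $H^*(D)^A$ for the invariants.

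\begin{conjecture}[Palmieri, \cite{Pal01}]\label{conj}
Let $p$ be odd.
\begin{enumerate}
\item (Generators) Let $B$ be a graded quotient Hopf algebra of $A$ in which $\xi_t^{p^s}$ is primitive. If $s\geq t$, then $b_{t,s}\in H^*(B)$ is nilpotent.
\item (Detection) Let $R$ be a bounded below $A$-comodule algebra. A class in $H^*(A;R)$ is nilpotent if and only if its image in $H^*(D;R)$ is nilpotent. In particular, this holds for $\Ext_A^*(M,M)$ when $M$ is finite-dimensional.
\item (Stratification) The map $H^*(A)\to H^*(D)^A$ is an $F$-isomorphism. That is, every class in the kernel is nilpotent, and every class in the target has a $p^n$-th power in the image for some $n$.
\end{enumerate}
\end{conjecture}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} is true for every odd prime.
\end{theorem}

Our proof of Proposition \ref{prop:kervaire} below adapts a device from the work of Belmont and Ray \cite{BR} on the $3$-primary Kervaire invariant problem. (A solution of that problem has since been announced in \cite{Ope}; we do not use it.) Building on Ravenel \cite{Rav78} and Hill, Hopkins, and Ravenel \cite{HHR}, they list the classes in the degree of a Kervaire class and separate them by restricting to a cyclic group of order $9$. They compute in that group with the Serre spectral sequence for $C_3\to C_9\to C_3$, where the periodicity class of the quotient becomes nilpotent.

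We use two similar steps to prove a vanishing statement. A regular unipotent matrix of size $p+1$ has order $p^2$. Restricting to the group it generates identifies a product of Kervaire classes with a power of the class that transgresses in the Serre spectral sequence, and so the product is zero.

\begin{proposition}\label{prop:kervaire}
In $H^*(A)$ we have $b_jb_{j+1}\cdots b_{j+p-1}=0$ for all $j\geq0$, and $b_j^{p^{p-1}}=0$ for all $j\geq1$.
\end{proposition}

A variant of the first relation reduces Conjecture \ref{conj}(1) to finite group schemes, where nilpotence is understood by work of Wilkerson \cite{Wil} and of Suslin, Friedlander, and Bendel \cite{SFB}. What remains is a question about commutative subgroups, which we answer using valuations. The passage from part (1) to parts (2) and (3) follows the outline of \cite{Pal99,Pal01}, with thick subcategory arguments from \cite{DHS,HS}.

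The remaining Kervaire class $b_0$ is not nilpotent in $H^*(A)$, but the element $\beta_1\in\pi_{2p^2-2p-2}(\mathbb S)$ that it detects is nilpotent. Toda \cite{Toda} proved that $\beta_1^{p^2-p+1}=0$, and Lee and Ravenel \cite{LR} proved that $\beta_1^{p^2-p-1}\neq0$ for $p\geq7$. We decide the power between these.

\begin{theorem}\label{thm:beta}
For every odd prime, $\beta_1^{p^2-p}=0$ in $\pi_*(\mathbb S)$. Hence for $p\geq7$ the nilpotence order of $\beta_1$ is exactly $p^2-p$.
\end{theorem}

The order was already known to be $6$ at $p=3$ and $18$ at $p=5$; see \cite{Rav}.

\textbf{Notation.} Throughout, $p$ is odd. We write $H^*(B;M)=\Ext_B^*(\F_p,M)$ for comodule cohomology, and $H^*(G)$ for the cohomology of the coordinate ring of a group scheme $G$. The internal degree of a class is its degree in the cobar complex. Classes are always bihomogeneous, and we suppress internal shifts. Let $P=\F_p[\xi_1,\xi_2,\dots]\subseteq A$, with $\Delta\xi_n=\sum_i\xi_{n-i}^{p^i}\otimes\xi_i$, and let $P(t)=P/(\xi_1,\dots,\xi_{t-1})$. The symbol $\doteq$ denotes equality up to a unit of $\F_p$.

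\textbf{Outline.} In Section \ref{sec:cyclic} we fix conventions and prove Proposition \ref{prop:kervaire}. In Section \ref{sec:Pt} we prove Conjecture \ref{conj}(1) for $B=P(t)$. Section \ref{sec:serre} studies the Serre spectral sequence associated to a primitive element, and Section \ref{sec:comm} treats commutative subgroups. We assemble these in Section \ref{sec:main} to prove Theorem \ref{thm:main}. Finally, in Section \ref{sec:beta} we prove Theorem \ref{thm:beta}; this uses only the generalities at the start of Section \ref{sec:cyclic}.

\section{Detection in a cyclic group}\label{sec:cyclic}

In this section we treat the Kervaire classes, for which the argument gives an exact relation. We begin with some standard facts.

A primitive $\chi$ of even degree in a commutative Hopf algebra or Hopf algebroid over $\F_p$ defines classes
$$h(\chi)=[\chi]\in H^1,\qquad b(\chi)=\Big[\sum_{0<i<p}\tfrac1p\tbinom pi\,\chi^i\otimes\chi^{p-i}\Big]\in H^2.$$
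Thus $b_{t,s}=b(\xi_t^{p^s})$. Let $\mathbf 1$ be the unit comodule, let $0\to\mathbf 1\to W(\chi)\to\mathbf 1\to0$ be the extension with class $h(\chi)$, and put $Y(\chi)=\Sym^{p-1}W(\chi)$. There is an exact sequence
\begin{equation}\label{eq:four}
0\to\mathbf 1\to Y(\chi)\xrightarrow{\,d/d\chi\,}Y(\chi)\to\mathbf 1\to0
\end{equation}
whose Yoneda class is a unit multiple of $b(\chi)$. Indeed, in the universal case $\F_p[\chi]$ the group $H^2$ is spanned by $b(\chi)$ in this degree, and over $\F_p[\chi]/(\chi^p)$ the sequence is one period of the minimal resolution.

In the evenly graded case there are Steenrod operations $P^i$ and $\beta P^i$, raising cohomological degree by $2i(p-1)$ and $2i(p-1)+1$; see \cite{May} and \cite[A1.5]{Rav}. They are additive and satisfy the Cartan formula, and $P^0$ is induced by the Frobenius. We have
$$P^0h(\chi)=h(\chi^p),\quad\beta P^0h(\chi)=\pm b(\chi),\quad P^0b(\chi)=b(\chi^p),\quad P^1b(\chi)=b(\chi)^p.$$
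All other operations vanish on $h(\chi)$ and $b(\chi)$. This follows from instability, except for $\beta P^0b(\chi)$, which lies in a zero group in the universal case.

\begin{lemma}\label{lem:steenrod}
In $H^*(P(t))$, for all $j\geq0$ and $i\geq1$ we have
$$b_{t,j}^{p^i}\,b_{t,j+t+i}\doteq b_{t,j+i}\,b_{t,j+t}^{p^i}.$$
\end{lemma}
\begin{proof}
Abbreviate $h_j=h(\xi_t^{p^j})$ and $b_j=b_{t,j}$. The coproduct of $\xi_{2t}^{p^j}$ gives $h_jh_{j+t}=0$. Applying $\beta P^0$ gives $b_jh_{j+t+1}\doteq h_{j+1}b_{j+t}$. Applying $P^1,P^p,\dots,P^{p^{i-2}}$ in turn gives
$$b_j^{p^{i-1}}h_{j+t+i}\doteq h_{j+i}\,b_{j+t}^{p^{i-1}}.$$
Now apply $\beta P^{p^{i-1}}$.
\end{proof}

We will work with group schemes $U$ whose coordinate ring is polynomial on some of the entries $g_{ca}$, $c>a$, of a lower unitriangular matrix. Give $g_{ca}$ the weight $\epsilon_c-\epsilon_a$, where the $\epsilon_a$ are a basis of a lattice. Filtering by powers of the augmentation ideal makes the generators primitive. This gives a May spectral sequence
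\begin{equation}\label{eq:may}
E_1=\Lambda[h_{g,j}]\otimes\F_p[b_{g,j}]\implies H^*(U),
\end{equation}
where $g$ runs over the generators and $j\geq0$. The weights of $h_{g,j}$ and $b_{g,j}$ are $p^j$ and $p^{j+1}$ times the weight of $g$. The filtration is finite in each weight.

\begin{lemma}\label{lem:cyclic}
Let $U$ be the group of all lower unitriangular matrices indexed by $0,\dots,p$, and let $\chi_a=g_{a+1,a}$. Then $b(\chi_0)\cdots b(\chi_{p-1})=0$ in $H^{2p}(U)$.
\end{lemma}
\begin{proof}
Let $\bar U$ be the quotient of $U$ by the central subgroup $\G_a$ with coordinate $g_{p0}$. The class of this extension is
$$\omega=\Big[\sum_{0<c<p}g_{pc}\otimes g_{c0}\Big]\in H^2(\bar U).$$
It maps to zero in $H^2(U)$. Both $\omega^p$ and $\Pi=\prod_ab(\chi_a)$ lie in the part of $H^{2p}(\bar U)$ of weight $p(\epsilon_p-\epsilon_0)$.

We first list the monomials of \eqref{eq:may} for $\bar U$ in this degree and weight. Every generator other than the $h_{g,0}$ has weight divisible by $p$. In a product of distinct $h_{g,0}$'s, each $\epsilon_a$ has coefficient of absolute value at most $p-1$, because $g_{p0}$ has been removed. Such a product has nonzero weight unless it is empty, so no $h_{g,0}$ occurs.

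The weight of every other generator is a sum of at least $p$ simple roots $\epsilon_{a+1}-\epsilon_a$, and the total weight is a sum of $p^2$ simple roots. So there are at most $p$ factors. To reach cohomological degree $2p$, the monomial must be $\prod_ab_{\chi_a,0}$. Hence the group containing $\omega^p$ and $\Pi$ has dimension at most one.

Now let $\gamma=1+N\in U(\F_p)$, where $N$ has ones on the subdiagonal and zeros elsewhere. Then $\gamma^p=1+N^p$ is a nontrivial central element. So $\gamma$ generates a copy of $C_{p^2}$, whose image in $\bar U(\F_p)$ is $C_p$. The restriction of $\omega$ to this image is the class of the nonsplit extension $C_p\to C_{p^2}\to C_p$, which is a polynomial generator of $H^*(C_p;\F_p)$. Thus $\omega^p\neq0$, and $\Pi$ is a multiple of $\omega^p$. It therefore vanishes in $H^*(U)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kervaire}]
It suffices to work in $H^*(P)$. The assignment $g_{ca}\mapsto\xi_{c-a}^{p^{a+j}}$ is a map of Hopf algebras from the coordinate ring of $U$ to $P$. So the first relation follows from Lemma \ref{lem:cyclic}.

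For $j\geq1$, Lemma \ref{lem:steenrod} and induction on $i$ give
$$b_j^{1+p+\dots+p^i}\doteq b_{j-1}^{p+\dots+p^i}\,b_{j+i}.$$
The product of these for $0\leq i\leq p-2$ is divisible by $b_{j-1}b_j\cdots b_{j+p-2}=0$. The total exponent of $b_j$ on the left is less than $p^p/(p-1)^2\leq p^{p-1}$.
\end{proof}

\section{The classes $b_{t,s}$ over $P(t)$}\label{sec:Pt}

For $t>1$ there are many more classes in the degree of interest, and we no longer list them. Instead we use a degree estimate to show that they are all detected in a finite subgroup scheme. Let $\G_{a(r)}=\Spec K[x]/(x^{p^r})$ be the Frobenius kernel of the additive group over a field $K$.

\begin{theorem}[Suslin--Friedlander--Bendel, \cite{SFB}]\label{thm:SFB}
Let $G$ be a finite infinitesimal group scheme over $\F_p$. A class $z\in H^*(G)$ is nilpotent if and only if $\nu^*z$ is nilpotent for every field $K\supseteq\F_p$, every $r$, and every homomorphism $\nu:\G_{a(r)}\to G_K$.
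\end{theorem}

\begin{lemma}\label{lem:product}
For all $j\geq0$, the product $b_{t,j}\,b_{t,j+t}\cdots b_{t,j+(p-1)t}$ is nilpotent in $H^*(P(t))$.
\end{lemma}
\begin{proof}
Let $U$ be the group of lower unitriangular matrices indexed by $0,\dots,pt$ with $g_{ca}=0$ for $0<c-a<t$. The coordinates $\chi_a=g_{(a+1)t,at}$, for $0\leq a<p$, are primitive. Using the map $g_{ca}\mapsto\xi_{c-a}^{p^{a+j}}$, it suffices to show that $\Pi=\prod_ab(\chi_a)$ is nilpotent in $H^*(U)$.

\emph{Step 1: reduction to a Frobenius kernel.} Grade by $|g_{ca}|=c-a$, so that every generator has degree at least $t$. Define the excess of a class of cohomological degree $n$ and internal degree $u$ to be $u-ptn/2$. All powers of $\Pi$ have excess zero.

In \eqref{eq:may}, only the finitely many exterior generators $h_{g,0}$ can have negative excess. So every monomial has excess at least $-C$, for some constant $C$. The generators $h_{g,i}$ and $b_{g,i}$ with $i\geq r$ have excess at least $p^rt-pt/2$. Choose $r$ so that this is greater than $C$.

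Let $U_{(r)}$ be the $r$-th Frobenius kernel. The map from the cobar complex of $U$ to that of $U_{(r)}$ is surjective in each filtration. On $E_1$ pages it is the quotient by the generators with $i\geq r$. So the kernel complex has a spectral sequence whose $E_1$ page is the ideal on these generators, and this ideal vanishes in excess zero. Hence $H^*(U)\to H^*(U_{(r)})$ is injective in excess zero.

\emph{Step 2: one-parameter subgroups.} By Theorem \ref{thm:SFB}, it now suffices to show that every homomorphism $\nu:\G_{a(k)}\to U_K$ kills some $\chi_a$. Let $X_l$ be the coefficient of $x^{p^l}$ in the matrix $\nu(x)$. The $X_l$ are the images of the generators of the group algebra $K[u_0,\dots,u_{k-1}]/(u_l^p)$ of $\G_{a(k)}$. So they commute, and $X_l^p=0$.

Put $X=\sum_lz_lX_l$, for indeterminates $z_l$. Then $X^p=0$. Since $X_{ca}=0$ for $c-a<t$, the $(pt,0)$ entry of $X^p$ is $\prod_aX_{(a+1)t,at}$. One of these factors must vanish. For this $a$, the primitive element $\nu^*\chi_a$ has zero coefficient on every $x^{p^l}$, and so it is zero.
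\end{proof}

\begin{proposition}\label{prop:Pt}
If $s\geq t$, then $b_{t,s}$ is nilpotent in $H^*(P(t))$.
\end{proposition}
\begin{proof}
Otherwise there is a prime ideal $\mathfrak p$ of the commutative ring $H^{\mathrm{even}}(P(t))$ not containing $b_{t,s}$. Lemma \ref{lem:steenrod} with $j=s-t$ and $i=t$ gives
$$b_{t,s-t}^{p^t}\,b_{t,s+t}\doteq b_{t,s}^{p^t+1}.$$
So $b_{t,s+t}\notin\mathfrak p$. By induction $b_{t,s+it}\notin\mathfrak p$ for all $i\geq0$, which contradicts Lemma \ref{lem:product}.
\end{proof}

\section{The Serre spectral sequence of a primitive}\label{sec:serre}

In this section $B$ is a graded quotient Hopf algebra of $A$, and $\chi\in B$ is a primitive of even degree $d>0$. Let $\bar B=B/(\chi)$. The sub-Hopf algebra $C$ generated by $\chi$ has dimension $p^m$, for some $0\leq m\leq\infty$. We make the following assumption:
\begin{equation}\label{eq:hyp}
b(\chi^{p^j})\text{ is nilpotent in }H^*(B)\text{ for all }j\geq0.
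\end{equation}
Our goal is to compare $H^*(B)$ with $H^*(\bar B)$ using the multiplicative Serre (or Cartan--Eilenberg) spectral sequence
\begin{equation}\label{eq:serre}
E_2^{a,b}=H^a(C;H^b(\bar B;M))\implies H^{a+b}(B;M).
\end{equation}
Here $M$ may be a bounded complex of comodules that is bounded below in internal degree. We call a differential graded comodule algebra satisfying these conditions a \emph{coefficient algebra}.

Let $\mathcal D$ be the bounded derived category of finite-dimensional graded $B$-comodules. Thick subcategories are understood to be closed under internal shifts. For $X\in\mathcal D$, the complex $\End(X)$ is a coefficient algebra, and its cohomology is the ring of graded self-maps of $X$. For finite $n\leq m$, let $Y_n\subseteq C$ be the span of the $\chi^i$ with $i<p^n$.

\begin{lemma}\label{lem:Y}
\begin{enumerate}
\item The thick subcategory of $\mathcal D$ generated by $Y_n$ contains $\F_p$.
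\item If $M$ is a $C$-comodule in internal degrees $\geq c$, then $H^a(C;M\otimes Y_n)$ lies in internal degrees $\geq c+ap^nd$. If $n=m$, it vanishes for $a>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $n<m$ and $b=b(\chi^{p^n})$. By \eqref{eq:four}, the cone of $b$ lies in the thick subcategory generated by $Y(\chi^{p^n})$. So does the cone of each power of $b$, and by \eqref{eq:hyp} one of these cones has $\F_p$ as a summand. Tensoring with $Y_n$ shows that $Y_n$ lies in the thick subcategory generated by $Y_n\otimes Y(\chi^{p^n})\cong Y_{n+1}$. Since $Y_0=\F_p$, the claim follows.

For (2), filter $M$ by degree to reduce to $M=\F_p$. As a comodule over $C/(\chi^{p^n})$, the comodule $Y_n$ is cofree of rank one. So $H^*(C;Y_n)$ is the cohomology of the sub-Hopf algebra generated by $\chi^{p^n}$, for which the assertion is clear from the cobar complex.
\end{proof}

\begin{proposition}\label{prop:inj}
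Let $R$ be a coefficient algebra. If $z\in H^*(B;R)$ has nilpotent image in $H^*(\bar B;R)$, then $z$ is nilpotent.
\end{proposition}
\begin{proof}
After taking a power, we may assume that the image is zero. Then $z$ has positive filtration in \eqref{eq:serre}. Let $u$ be its internal degree. Take $n=m$ if $m$ is finite, and otherwise choose $n$ with $p^nd>u$.

For $w\in H^*(B;R\otimes Y_n)$, the class $z^kw$ has filtration at least $k$ and internal degree $ku+|w|$. Since $H^*(\bar B;R\otimes Y_n)=H^*(\bar B;R)\otimes Y_n$, Lemma \ref{lem:Y}(2) shows that $z^kw=0$ for large $k$. Thus $z^{-1}H^*(B;R\otimes Y_n)=0$.

The objects $X$ with $z^{-1}H^*(B;R\otimes X)=0$ form a thick subcategory. By Lemma \ref{lem:Y}(1) it contains $\F_p$, and so $z$ is nilpotent.
\end{proof}

\begin{proposition}\label{prop:surj}
If $y\in H^*(\bar B)$ is $C$-invariant, then $y^{p^k}$ is in the image of $H^*(B)$ for some $k$.
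\end{proposition}
\begin{proof}
We may assume that $y$ has even total degree, since otherwise $y^2=0$. Call a graded self-map $f$ of $X\in\mathcal D$ a \emph{$y$-map} if it restricts over $\bar B$ to $y^{p^k}\cdot\mathrm{id}$ for some $k$. We must show that $\F_p$ has a $y$-map.

Let $u$ be the internal degree of $y$, and choose $n$ as in the previous proof. The class $y\otimes\mathrm{id}$ lies in $E_2^{0,*}$ of \eqref{eq:serre} for $\End(Y_n)=Y_n^\vee\otimes Y_n$. The dual $Y_n^\vee$ lies in degrees greater than $-p^nd$. By Lemma \ref{lem:Y}(2), the groups $E_2^{a,*}$ with $a\geq2$ vanish in internal degree $u$. So $y\otimes\mathrm{id}$ is a permanent cycle, and $Y_n$ has a $y$-map.

By Lemma \ref{lem:Y}(1), it remains to show that the objects with a $y$-map form a thick subcategory. We argue as in \cite{HS}. Closure under shifts and retracts is clear. Let $X\xrightarrow{g}X'\to X''$ be a cofiber sequence, and let $f$ and $f'$ be $y$-maps of $X$ and $X'$. We may take them to have the same degree.

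The self-maps $f^\vee\otimes1$ and $1\otimes f'$ of $X^\vee\otimes X'$ commute and agree over $\bar B$. By Proposition \ref{prop:inj}, their difference is nilpotent, so their $p^l$-th powers agree for large $l$. After replacing $f$ and $f'$ by these powers, we have $f'g=gf$.

Choose a compatible self-map $f''$ of $X''$. Over $\bar B$, we can write $f''=y^{p^k}+e$, where $(0,0,e)$ is a map of triangles. Hence $e^2=0$. Since $e$ commutes with $y$, the map $(f'')^p$ is a $y$-map.
\end{proof}

\section{Commutative subgroups}\label{sec:comm}

In this section we show that a commutative subgroup of $\Spec P$ on which the $\xi_i$ are nilpotent satisfies the equations defining $D$. If $a_i$ is the restriction of $\xi_i$ to the subgroup, commutativity is the symmetry condition in the next statement.

\begin{proposition}\label{prop:comm}
Let $R$ be a commutative algebra over a field $K$ of characteristic $p$, and let $a_1,a_2,\dots\in R$ be nilpotent. Suppose that for every $N$ the tensor
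$$T_N=\sum_{i=1}^{N-1}a_i\otimes a_{N-i}^{p^i}\in R\otimes_KR$$
is symmetric. Then $a_j^{p^j}=0$ for all $j$.
\end{proposition}

We may assume that some $a_i$ is nonzero. For a nonzero nilpotent element $a$, let $v(a)$ be the largest $e$ with $a^{p^e}\neq0$, and put $v(0)=-\infty$. The conditions $v(a)\leq e$ define a filtration of the nilradical by $K$-subspaces. We have $v(a^{p^i})=v(a)-i$ if $v(a)\geq i$, and $a^{p^i}=0$ otherwise. Write $\alpha_i=v(a_i)$. The goal is to show that $\alpha_j<j$.

\begin{lemma}\label{lem:growth}
We have $\alpha_j\leq O(\log j)$ as $j\to\infty$.
\end{lemma}
\begin{proof}
Let $t$ be least with $a_t\neq0$, and choose a linear functional $\phi$ with $\phi(a_t)=1$. Apply $\phi\otimes1$ to the symmetry of $T_{t+j}$, where $j\geq t$. This gives
$$\sum_{i=t}^j\phi(a_i)\,a_{t+j-i}^{p^i}=\sum_{i=t}^j\phi\big(a_{t+j-i}^{p^i}\big)\,a_i.$$
The first term on the left is $a_j^{p^t}$. Putting $m(j)=\max(t,\alpha_1,\dots,\alpha_j)$, we obtain
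\begin{equation}\label{eq:growth}
m(j)\leq\max\Big(m(j-1),\ t+\max\{\alpha_i: t\leq i\leq j,\ \alpha_{t+j-i}\geq i\}\Big).
\end{equation}
If $j>\alpha_t$, the index $i=j$ does not occur on the right, so $m(j)\leq m(j-1)+t$. Hence $m(j)\leq cj$ for some constant $c$.

Now $\alpha_{t+j-i}\geq i$ implies $i\leq c(t+j)/(c+1)$. So there is a constant $\theta<1$ such that, for large $j$, only indices $i\leq\theta j$ occur in \eqref{eq:growth}. Thus $m(j)\leq\max\big(m(j-1),\,t+m(\lfloor\theta j\rfloor)\big)$ for large $j$, which gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comm}]
For $s>0$, let
$$\Phi(s)=\max_i\,(\alpha_i-si).$$
By Lemma \ref{lem:growth}, this is a convex piecewise linear function with a locally finite set of corners. Away from the corners the maximizing index is unique. It is a non-increasing function of $s$.

Suppose that the proposition fails. Then $\rho=\max_i\alpha_i/i$ is at least 1; the maximum exists by Lemma \ref{lem:growth}. Let $j$ be the least index attaining it, so that $\alpha_j\geq j$. There is an interval $(\rho,\rho')$ on which $j$ is the unique maximizing index for $\Phi$.

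\emph{Step 1: a functional equation.} Fix positive real numbers $\mu_1,\mu_2,\lambda$. Filter the tensor square of the nilradical by the tensor product of the filtrations $\mu_1v$ and $\mu_2v$. Thus $\|a\otimes a'\|=\mu_1v(a)+\mu_2v(a')$. Put
$$\|T\|_{\mu_1,\mu_2,\lambda}=\max_N\big(\|T_N\|-\lambda N\big).$$
If $\alpha_l\geq i$, the term $a_i\otimes a_l^{p^i}$ contributes
$$\mu_1\Big(\alpha_i-\frac{\lambda+\mu_2}{\mu_1}\,i\Big)+\mu_2\Big(\alpha_l-\frac{\lambda}{\mu_2}\,l\Big).$$
If $\alpha_l<i$, the term is zero. Suppose that the two expressions in parentheses have unique maximizing indices $i$ and $l$, and that $\alpha_l\geq i$. Then this one term strictly dominates all the others, and so
\begin{equation}\label{eq:norm}
\|T\|_{\mu_1,\mu_2,\lambda}=\mu_1\Phi\Big(\frac{\lambda+\mu_2}{\mu_1}\Big)+\mu_2\Phi\Big(\frac\lambda{\mu_2}\Big).
\end{equation}

Consider the open region
$$\Omega=\{(\lambda,\mu):\rho<\lambda<\rho',\ 1<\mu<1+1/\lambda\}.$$
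We check the condition $\alpha_l\geq i$ at a generic point of $\Omega$, for both $(\mu_1,\mu_2)=(\mu,1)$ and $(\mu_1,\mu_2)=(1,\mu)$. In both cases the first argument of $\Phi$ is greater than $\lambda$, so $i\leq j$. In both cases the second argument $s$ is at most $\lambda$, so $l\geq j$. Therefore
$$\alpha_l\geq\alpha_j+s(l-j)\geq j\geq i.$$
Since each $T_N$ is symmetric, $\|T\|_{\mu,1,\lambda}=\|T\|_{1,\mu,\lambda}$. By \eqref{eq:norm} and continuity,
\begin{equation}\label{eq:functional}
\mu\,\Phi\Big(\frac{\lambda+1}\mu\Big)+\Phi(\lambda)=\Phi(\lambda+\mu)+\mu\,\Phi\Big(\frac\lambda\mu\Big)\qquad\text{on }\Omega.
\end{equation}

\emph{Step 2: comparing corners.} Choose $\lambda_0\in(\rho,\rho')$ such that $\lambda_0+1$ is not a corner, and let $i$ be the maximizing index at $\lambda_0+1$. For $\lambda=\lambda_0$ and $\mu$ close to 1, equation \eqref{eq:functional} reduces to
$$(\mu-1)(\alpha_i-\alpha_j+i)=0.$$
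So $i\neq j$, and $\Phi$ has a corner at some $c$ with $\lambda_0<c<\lambda_0+1$.

The line $\lambda+1=c\mu$ meets $\Omega$, and the left side of \eqref{eq:functional} is not differentiable at any point of this line in $\Omega$. The right side is differentiable away from a locally finite family of lines, each of the form $\lambda+\mu=c'$ or $\lambda=c'\mu$. None of these is the line $\lambda+1=c\mu$. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:profinite}
Let $B$ be a graded quotient Hopf algebra of $P$ in which every $\xi_i$ is nilpotent. If $\xi_t^{p^s}$ is primitive and $s\geq t$, then $b_{t,s}$ is nilpotent in $H^*(B)$.
\end{corollary}
\begin{proof}
Let $B_n$ be the sub-Hopf algebra generated by $\xi_1,\dots,\xi_n$. It is the coordinate ring of a finite infinitesimal group scheme. Suppose that $b_{t,s}$ is not nilpotent in $H^*(B)$. Then it is not nilpotent in $H^*(B_n)$ for any $n\geq t$. Theorem \ref{thm:SFB} gives fields $K_n$ and maps of Hopf algebras
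$$B_n\otimes K_n\to R_n=K_n[x]/(x^{p^{r_n}})$$
that do not kill $\xi_t^{p^s}$.

Take ultraproducts $K$ and $R$ of the $K_n$ and the $R_n$ along a nonprincipal ultrafilter, and let $a_i\in R$ be the image of $\xi_i$. Each $a_i$ is nilpotent, since $\xi_i$ is, and $a_t^{p^s}\neq0$.

Linear independence of finitely many elements of $R$ over $K$ is equivalent to linear independence in almost all $R_n$. So $R\otimes_KR$ embeds in the ultraproduct of the $R_n\otimes_{K_n}R_n$. Each $R_n$ is cocommutative, and hence each $T_N$ is symmetric. Proposition \ref{prop:comm} gives $a_t^{p^t}=0$, which is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We apply the results of Section \ref{sec:serre} twice. The first application reduces to a Hopf algebra that is larger than $D$ but is covered by Corollary \ref{cor:profinite}. This proves part (1) of the conjecture, which is the input needed for the second application.

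\begin{lemma}\label{lem:tower}
Let $B=B^0\to B^1\to\cdots$ be graded quotients of $A$, with colimit $B^\infty$. Suppose that each $B^{i+1}$ is the quotient of $B^i$ by a primitive satisfying \eqref{eq:hyp}. Then for every coefficient algebra $R$, a class in $H^*(B;R)$ is nilpotent if its image in $H^*(B^\infty;R)$ is.
\end{lemma}
\begin{proof}
In any bounded range of degrees, $B^i\to B^\infty$ is an isomorphism for large $i$. So a class that vanishes over $B^\infty$ vanishes over some $B^i$. Now apply Proposition \ref{prop:inj} $i$ times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part (1).} The class $b_{t,s}$ comes from the sub-Hopf algebra of $B$ generated by the $\xi_i$. So we may assume that $B$ is a quotient of $P$. Let $n_i=1+2+\dots+i$, with $n_0=0$, and put
$$B^i=B/(\xi_1^{p^{n_1}},\dots,\xi_i^{p^{n_i}}).$$
Suppose that $B^{i-1}$ is a Hopf algebra. The $p^{n_{i-1}}$-th powers of $\xi_1,\dots,\xi_{i-1}$ vanish in it. So $\xi_k\mapsto\xi_k^{p^{n_{i-1}}}$ defines a map of Hopf algebras $P(i)\to B^{i-1}$, which multiplies degrees by $p^{n_{i-1}}$.

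This map sends $\xi_i^{p^i}$ to $\chi=\xi_i^{p^{n_i}}$. Hence $\chi$ is primitive, $B^i$ is a Hopf algebra, and $b(\chi^{p^j})$ is the image of $b_{i,i+j}$. By Proposition \ref{prop:Pt}, $\chi$ satisfies \eqref{eq:hyp}.

Every $\xi_i$ is nilpotent in $B^\infty$. So $b_{t,s}$ is nilpotent over $B^\infty$ by Corollary \ref{cor:profinite}, and over $B$ by Lemma \ref{lem:tower}.

\emph{Part (2).} Let $D^t=A/(\xi_1^p,\dots,\xi_t^{p^t})$, so that $D^0=A$ and $D^\infty=D$. In $D^{t-1}$ the element $\chi=\xi_t^{p^t}$ is primitive, because every middle term of its coproduct contains some $\xi_i^{p^t}$ with $0<i<t$. By part (1), the classes $b(\chi^{p^j})=b_{t,t+j}$ are nilpotent. Lemma \ref{lem:tower} shows that restriction from $D^t$ to $D$ detects nilpotence for every $t\geq0$. The case $t=0$ is the assertion.

\emph{Part (3).} The kernel consists of nilpotent classes by part (2). Let $y\in H^*(D)^A$. We may assume that $y$ has even total degree. We show by downward induction on $t$ that some $y^{p^n}$ lifts to $H^*(D^t)$. This holds for large $t$, since $D^t\to D$ is then an isomorphism through the internal degree of $y$.

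Suppose that $z\in H^*(D^t)$ lifts $y^{p^n}$. The quotient $D^t$ is normal. The conjugation coaction $\psi$ on $H^*(D^t)$ is multiplicative, is compatible with restriction to $D$, and factors through the even Hopf algebra $\F_p[\xi_1^p,\dots,\xi_t^{p^t}]$. Write
$$\psi(z)=1\otimes z+\sum_ic_i\otimes z_i,$$
where the sum is finite and the $c_i$ are linearly independent of positive degree. Since $y$ is invariant, each $z_i$ restricts to zero over $D$. So each $z_i$ is nilpotent.

All the terms have even total degree, so they commute. It follows that $z^{p^l}$ is invariant for large $l$. By Proposition \ref{prop:surj}, a further $p^k$-th power lifts to $H^*(D^{t-1})$. This completes the induction.
\end{proof}

The nilpotence of the Kervaire classes is an instance of the following statement about $P^0$-families.

\begin{corollary}
Let $z\in H^*(P)$ have positive cohomological degree. Then the image of $(P^0)^nz$ in $H^*(A)$ is nilpotent for all sufficiently large $n$.
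\end{corollary}
\begin{proof}
Represent $z$ by a cocycle in the reduced cobar complex involving only $\xi_1,\dots,\xi_m$. For $n\geq m$, the $n$-fold Frobenius of this cocycle is zero over $D$.
\end{proof}

\begin{remark}
We do not compute the invariant ring $H^*(D)^A$. Our proof also gives no explicit nilpotence order for $b_{t,s}$ when $t>1$.
\end{remark}

\section{The nilpotence order of $\beta_1$}\label{sec:beta}

In this section we prove Theorem \ref{thm:beta}. We work $p$-locally, put $q=2p-2$, and write $\Ext^{s,u}(M)=\Ext^{s,u}_{BP_*BP}(BP_*,M)$. We use two published results: Toda's relation $\alpha_1\beta_1^p=0$ in $\pi_*(\mathbb S)$ \cite{Toda}, and the fact that $\Ext^{2,p^2q}(BP_*)$ is generated by $\beta_{p/p}$ \cite{MRW}.

The main step is to show that $\alpha_1\beta_{p/p}^{p-1}$ is divisible by $\beta_1$ on the Adams--Novikov $E_2$ page. At $p=3$ and $p=5$ this can be seen in the calculations of \cite{Rav}. A related divisibility of $\beta_{p/p}^p$ is used in \cite{HW}.

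We first work over the Hopf algebroid $(BP_*/p,\,BP_*BP/p)$. In this section we write $h_j=h(t_1^{p^j})$ and $b_j=b(t_1^{p^j})$. Let
$$T=t_1^p-v_1^{p-1}t_1.$$
This is primitive, and $\eta_R(v_2)=v_2+v_1T$. So $v_1h(T)=0$. The class $\beta_{p/p}$ is the image of $h(T^p)$ under the connecting map $\delta:\Ext^*(BP_*/p)\to\Ext^{*+1}(BP_*)$, and its reduction mod $p$ is $\pm b(T)$.

\begin{lemma}\label{lem:divisible}
The class $v_1b(T)^{p-1}$ is divisible by $b_0$ in $\Ext^*(BP_*/p)$.
\end{lemma}
\begin{proof}
Let $W=W(T)$. A class lifts along $W\to\mathbf 1$ exactly when it is killed by $h(T)$. By \eqref{eq:four}, a class that lifts along $\Sym^{p-1}W\to\mathbf 1$ is killed by $b(T)$. Since $v_1$ lifts to $W$, the class $v_1^{p-1}$ lifts to $\Sym^{p-1}W$. Thus
$$v_1^{p-1}b(T)=0.$$

The coproduct of $t_2$ gives $h_0h_1=\pm v_1b_0$. Applying $\beta P^0$ gives $h_1b_1\doteq h_2b_0$. By additivity of $\beta P^0$, we also have $b(T)=b_1-v_1^{p(p-1)}b_0$. Therefore
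\begin{equation}\label{eq:hb}
h(T)b(T)=h_1b(T)-h_0v_1^{p-1}b(T)=h_1b_1-v_1^{p(p-1)}h_1b_0\in(b_0).
\end{equation}

Let $Q$ be the cone of $b_0$ in the derived category of comodules, with unit $\mathbf 1\to Q$. The second cell of $Q$ has odd total degree, so its symmetric square vanishes. Since $p$ is odd, this gives $\Sym^2Q\simeq Q$. In particular, there is a unital multiplication $Q\otimes Q\to Q$.

By \eqref{eq:hb}, the image of $b(T)$ in $\Ext^2(Q)$ lifts to $\Ext^2(W\otimes Q)$. Multiply $p-2$ copies of this lift with a lift of $v_1$ to $W$. This shows that the image of $v_1b(T)^{p-2}$ in $\Ext^*(Q)$ lifts to $\Ext^*(\Sym^{p-1}W\otimes Q)$. It is therefore killed by $b(T)$. So $v_1b(T)^{p-1}$ vanishes in $\Ext^*(Q)$, which means that it is divisible by $b_0$.
\end{proof}

Let $K=S^0\cup_{\alpha_1}e^q$. Put $Y=\Sym^{p-1}K$ and $\bar Y=\Sym^{p-2}K$; these are summands of smash powers of $K$. Their $BP$-homologies are the spans of the $t_1^i$ for $i\leq p-1$ and for $i\leq p-2$. Let $\iota:S^0\to Y$ be the bottom cell, and let $\pi:Y\to S^{(p-1)q}$ be the projection to the top cell. There is a map
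$$r:Y\to K\wedge\bar Y\to\Sigma^q\bar Y\to\Sigma^qY,$$
which we normalize to induce $d/dt_1$. Since $r$ factors through $\bar Y$, we have $\pi r=0$.

\begin{lemma}\label{lem:theta}
There is a class $\theta\in\Ext^{2p-2,\,((p-1)p^2+1)q}(BP_*Y)$ with $r_*\theta=\iota_*\beta_{p/p}^{p-1}$.
\end{lemma}
\begin{proof}
Consider the short exact sequences
$$0\to BP_*\to BP_*Y\xrightarrow{d/dt_1}BP_*\bar Y\to0,\qquad0\to BP_*\bar Y\to BP_*Y\to BP_*\to0,$$
with connecting maps $\delta_1$ and $\delta_2$. The composite $\delta_1\delta_2$ is multiplication by a class in $\Ext^2(BP_*)$. By \eqref{eq:four}, this class reduces mod $p$ to a unit multiple of $b_0$.

The map $\delta$ is $\Ext^*(BP_*)$-linear and $\delta(v_1)=\alpha_1$. So applying $\delta$ to Lemma \ref{lem:divisible} shows that $\alpha_1\beta_{p/p}^{p-1}$ is in the image of $\delta_1\delta_2$.

If $i:BP_*\to BP_*\bar Y$ is the bottom cell, then $\delta_1i_*$ is multiplication by $\pm\alpha_1$. Hence $i_*\beta_{p/p}^{p-1}-\delta_2x$ is in the kernel of $\delta_1$ for some $x$. It is then the image under $d/dt_1$ of a class $\theta$. Mapping from $\bar Y$ to $Y$ kills $\delta_2x$ and gives the result.
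\end{proof}

\begin{lemma}\label{lem:line}
The group $\Ext^{s,u}(BP_*Y)$ vanishes unless $q$ divides $u$ and $u\geq(s-2)p^2q/2$.
\end{lemma}
\begin{proof}
The first condition is sparseness. By the algebraic Novikov spectral sequence \cite[\S4.4]{Rav}, followed by the filtration of the coefficients by degree, it suffices to prove the inequality for $H^*(P;Y(\xi_1))$. The May spectral sequence for this group starts from the exterior algebra on the $h(\xi_i^{p^j})$ tensored with the polynomial algebra on the $b(\xi_i^{p^j})$, where $(i,j)\neq(1,0)$. Apart from the two exterior generators $h(\xi_1^p)$ and $h(\xi_2)$, every generator has internal degree at least $p^2q/2$ times its cohomological degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:beta}]
Since $\alpha_1\beta_1^p=0$, there is an element $g\in\pi_{p^2q-2}(K)$ that projects to $\beta_1^p$ on the top cell. By sparseness, $g$ has Adams--Novikov filtration at least 2. Its class in $\Ext^{2,p^2q}(BP_*K)$ vanishes on the top cell, because $\beta_1^p$ has filtration at least $2p$. So this class is $c\beta_{p/p}$ on the bottom cell, for some scalar $c$.

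Let $f\in\pi_*(Y)$ be the image of $g^{\wedge(p-1)}$. Then $\pi f=\beta_1^{p(p-1)}$. The element $f$ has filtration at least $2p-2$, and its class in that filtration is $c^{p-1}\iota_*\beta_{p/p}^{p-1}$.

The possible targets of differentials on the class $\theta$ of Lemma \ref{lem:theta} lie in the bidegrees
$$(s,u)=\big(2p-1+mq,\ ((p-1)p^2+1+m)q\big),\qquad m\geq1.$$
The classes in the stem of $f$ with filtration greater than $2p-2$ lie in the bidegrees
$$(s,u)=\big(2p-2+mq,\ ((p-1)p^2+m)q\big),\qquad m\geq1.$$
Both families of groups vanish by Lemma \ref{lem:line}, since $(m(p-1)-1)p^2>m+1$.

So $\theta$ is represented by an element $\tilde\theta\in\pi_*(Y)$, and $f=c^{p-1}r\tilde\theta$. We conclude that
$$\beta_1^{p^2-p}=\pi f=c^{p-1}\pi r\tilde\theta=0.$$
The statement about the exact order now follows from the theorem of Lee and Ravenel \cite{LR} that $\beta_1^{p^2-p-1}\neq0$ for $p\geq7$.
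\end{proof}

\end{document}
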